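\documentclass[11pt, a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Hk}{\mathsf{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\dist}{\operatorname{dist}}

\title[Zeros of sums of cosines]{The minimal number of zeros of a sum of cosines}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A random trigonometric polynomial with $N$ terms has of order $N$ real zeros. Littlewood asked how few zeros a sum of $N$ cosines with distinct integer frequencies can have. We prove that every such sum changes sign at least $c\log N/(\log\log N)^{6}$ times in a period. This is exponentially larger than the bound $(\log\log N)^{1-o(1)}$ of Bedert. For cosine polynomials $f$ with bounded integer coefficients of either sign, we obtain $(\log|f(0)|)^{1/2-o(1)}$ sign changes.
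\end{abstract}

\maketitle

\section{Introduction}

Two questions may be asked about the real zeros of a family of trigonometric polynomials: how many a typical member has, and how few any member can have. The first is by now well understood. This paper concerns the second, for polynomials with bounded integer coefficients.

\subsection{Background}

Dunnage \cite{D} showed that $\sum_{n\le N}a_n\cos nt$, with independent standard Gaussian $a_n$, has about $2N/\sqrt3$ zeros in a period. For the stationary version of this ensemble, Granville and Wigman \cite{GW} proved that the number of zeros has variance asymptotic to $cN$, confirming a prediction of \cite{BBL}, and that it obeys a central limit theorem. The variance stays linear for other laws of the coefficients, discrete ones included \cite{BCP,DNN}, and deviations of order $N$ are exponentially unlikely \cite{NZ}.

The extremal question goes back to Littlewood \cite[Problem 22]{L}. Let $Z(N)$ be the least number of zeros in $[0,2\pi)$ of
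\begin{equation}\label{eq:cos}
\cos n_1t+\dots+\cos n_Nt,
\end{equation}
where $n_1,\dots,n_N$ are distinct integers. Littlewood suggested that $Z(N)$ might be $N-1$, or not much less. Borwein, Erd\'elyi, Ferguson and Lockhart \cite{BEFL} disproved this by subtracting a random trigonometric polynomial from a Dirichlet kernel, which gave examples with $O(N^{5/6}\log N)$ zeros. Ju\v{s}kevi\v{c}ius and Sahasrabudhe \cite{JS} and Konyagin \cite{K2} reduced this to $O((N\log N)^{2/3})$.

Lower bounds have been much harder to find. Following work of Borwein and Erd\'elyi \cite{BE}, it was proved independently by Erd\'elyi \cite{E1} and Sahasrabudhe \cite{S} that $Z(N)\to\infty$. Sahasrabudhe obtained $Z(N)\ge(\log\log\log N)^{1/2-o(1)}$, and Erd\'elyi \cite{E2} raised the exponent to $1-o(1)$. The strongest bound known to us is due to Bedert \cite{B}:
\[
Z(N)\ge(\log\log N)^{1-o(1)}.
\]
These results apply more generally to cosine polynomials $f$ with coefficients in a fixed finite set of integers, with $|f(0)|$ in place of $N$.

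\subsection{Statement of results}

\begin{theorem}\label{thm:main}
There is an absolute constant $c>0$ such that, for all sufficiently large $N$ and all distinct integers $n_1,\dots,n_N$, the sum \eqref{eq:cos} changes sign at least
\[
c\,\frac{\log N}{(\log\log N)^{6}}
\]
times on $[0,2\pi)$.
\end{theorem}

More generally, write $e(x)=e^{2\pi ix}$ and consider trigonometric polynomials
\begin{equation}\label{eq:f}
f(x)=\sum_{k\in\Z}a(k)e(kx),\qquad a(-k)=a(k)\in\{-H,\dots,H\}.
\end{equation}
Let $Z_f$ be the number of sign changes of $f$ on $\T=\R/\Z$.

\begin{theorem}\label{thm:gen}
For every integer $H\ge1$ there is $c_H>0$ with the following property. Let $f$ be as in \eqref{eq:f}, and let $N=|f(0)|$ be sufficiently large in terms of $H$.
\begin{enumerate}
\item If $a(k)\ge0$ for all $k$, then $Z_f\ge c_H\log N/(\log\log N)^{6}$.
\item In general, $Z_f\ge c_H(\log N)^{1/2}/(\log\log N)^{4}$.
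\end{enumerate}
\end{theorem}

Theorem \ref{thm:main} is part (1) with $H=2$, applied to $f(x)=2\sum_j\cos(2\pi n_jx)$. The degree of $f$ is unrestricted. In part (2) one cannot replace $|f(0)|$ by the number of terms, because (compare \cite{E1})
\[
\cos t+\sum_{k=0}^{2n}(-1)^k\cos(2k+1)t=\cos t+\frac{1+\cos(4n+2)t}{2\cos t}
\]
changes sign only twice.

Theorem \ref{thm:main} does not determine the order of $Z(N)$. Our argument counts dyadic scales between $1$ and $N$, so it cannot go beyond $\log N$. Whether $Z(N)$ grows like a power of $N$ remains open.

\subsection{Plan of the paper}

Section \ref{sec:L1} turns the scarcity of sign changes into an $L^1$ bound. Section \ref{sec:proof} deduces Theorem \ref{thm:gen} from two propositions on the structure of the coefficients, which are proved in sections \ref{sec:defects} and \ref{sec:scales}. Two facts about linear recurrences are proved in the appendix.

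\subsection{On the proof of Theorem \ref{thm:main}}

We keep the opening of the scheme developed in \cite{BE,E1,S,E2,B}. One multiplies $f$ by a polynomial vanishing at its $d$ sign changes and bounds the $L^1$ norm of the product. One then appeals to the solution of Littlewood's $L^1$ conjecture \cite{K1,MPS}, to conclude that $a(k)$ is periodic on each of a few intervals.

The difficulty is that the coefficients of the product can be extremely small without vanishing. We avoid estimating individual coefficients. Our multiplier is bounded and has constant term $1$, so it nearly preserves the Hankel determinants of $a$, which are integers. This use of integrality is in the tradition of Kronecker, P\'olya and Szeg\H{o}. Combined with the construction of McGehee, Pigno and Smith \cite{MPS}, it shows that periodicity breaks down at no more than about $\exp(\sqrt d)$ places. (In this paragraph and the next we ignore factors $\log\log N$.)

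These places could still be present at every dyadic scale. The second step shows that they occupy only about $d$ scales. For this we charge each such scale, or run of scales, to the decrease of a normalized Toeplitz determinant. One half of the argument is an analogue of Paley's inequality for lacunary coefficients.

Finally, suppose that $a(k)$ is periodic for $k$ of size about $\ell$, and that $f$ keeps its sign for $x$ of size about $1/\ell$. Then the averages of $a$ over intervals of length $\ell$ vary slowly, {\em everywhere} on $\Z$. These averages have to fall to zero somewhere, and they can do so slowly at only a few scales.

\section{An $L^1$ bound and Hankel matrices}\label{sec:L1}

\subsection{Some conventions}

Throughout, $f$ is as in Theorem \ref{thm:gen}. Replacing $f$ by $-f$ if necessary, we assume $N=f(0)$. Implied constants depend only on $H$, and $N$ is large in terms of $H$. Let $\cZ\subset\T$ be the set of sign changes of $f$, and put
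\[
L=\log N,\qquad \Lambda=\log L,\qquad d=Z_f+2.
\]
We may assume $d\le L$. We use the parameters
\[
q=\lceil d\Lambda^3\rceil,\quad n_0=\lfloor L^{25}\rfloor,\quad n_1=\lceil L^{26}\rceil,\quad n_2=(n_1+1)^{2H+1},\quad \beta=\frac1{10\Lambda}.
\]
Thus $n_2\ge L^{78}$ and $\log n_2\ll\Lambda$. Let $\cF\subset\T$ be the set of fractions with denominator at most $q$, and let $\Xi=\cZ\cup\cF$. Then $|\cF|\le q^2$, $|\Xi|\le L^3$ and $\Xi=-\Xi$.

For a sequence $b$ we write
\[
\Hk^k_r(b)=\big(b(k+i+j)\big)_{0\le i,j<r}.
\]
The singular values of a matrix $A$ are $s_1(A)\ge s_2(A)\ge\cdots$, and their sum is its trace norm. We use the following standard facts \cite{Bh}:
\begin{equation}\label{eq:weyl}
s_{i+j-1}(A+B)\le s_i(A)+s_j(B),\qquad s_{i+j-1}(AB)\le s_i(A)s_j(B),
\end{equation}
and the trace norm of a block matrix is at least the sum of the trace norms of its diagonal blocks.

\subsection{The $L^1$ bound}

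\begin{proposition}\label{prop:R}
There is a polynomial $R(x)=1+\sum_{k=1}^{n_0}r_ke(kx)$ with real coefficients such that:
\begin{enumerate}
\item $|R|\le2$ on $\T$, and $R$ vanishes on $\Xi$;
\item $|R(x)|\ge1/2$ whenever $\dist(x,\Xi)\ge L^{-18}$;
\item the function $g=|R|^2f$ satisfies $\|g\|_1\le K$, where $K=C\sqrt d\,\Lambda$ and $C\ge1$ depends only on $H$.
\end{enumerate}
\end{proposition}

\begin{lemma}\label{lem:weight}
For $m\ge2$ let $w_m(x)=\min\{1,m\dist(x,\cZ)\}$, with $w_m=1$ if $\cZ$ is empty. Then $\int_\T|f|w_m\ll\sqrt d\log m$.
\end{lemma}

\begin{proof}
Let $\sigma=\pm1$ be the step function with jumps at $\cZ$ for which $|f|=\sigma f$. Put $\psi=\sigma w_m$. Then $\int|f|w_m\le H\sum_k|\hat\psi(k)|$, and we bound this sum by Bernstein's method. The function $\psi$ is bounded by $1$, is $m$-Lipschitz, and has total variation at most $2d$. Hence
\[
\int_\T|\psi(x+y)-\psi(x)|^2dx\le 2dy\min\{2,my\}\qquad(y>0).
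\]
Take $y=2^{-j-2}$. Since $|e(ky)-1|\ge\sqrt2$ for $2^j\le|k|<2^{j+1}$, Parseval's identity and the Cauchy--Schwarz inequality give
\[
\sum_{2^j\le|k|<2^{j+1}}|\hat\psi(k)|\ll\big(d\min\{1,m2^{-j}\}\big)^{1/2}.
\]
Summing over $j\ge0$ proves the lemma.
\end{proof}

If all $a(k)\ge0$, then $|f|\le N$. Lemma \ref{lem:weight} with $m=N$ then gives
\begin{equation}\label{eq:L1}
\|f\|_1\ll\sqrt d\,L+d\ll L^2.
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:R}]
We use a crude form of a device of Hal\'asz (see \cite[Chapter 5]{M}). Put $\varrho=1-L^{-20}$ and $p=\lceil L^{21}\rceil$, so that $\varrho^p\le e^{-L}$. Define
\[
h(z)=\frac{(1-z)(1-\varrho^pz^p)}{1-\varrho z},\qquad R(x)=\prod_{\xi\in\Xi}h\big(e(x-\xi)\big).
\]
Here $h$ is a polynomial of degree $p$ with $h(0)=1$ and $h(1)=0$. On the unit circle,
\[
|1-\varrho z|^2=(1-\varrho)^2+\varrho|1-z|^2 .
\]
It follows that $|h|\le1+L^{-19}$ and $|h|\le2L^{20}|1-z|$ there, and that $|h|\ge1-L^{-4}$ if $|1-z|\ge L^{-18}$. There are at most $L^3$ factors, so (1) and (2) hold and $|R|\ll w_m$ with $m=L^{20}$. Lemma \ref{lem:weight} now gives (3).
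\end{proof}

From now on $u=\hat g$. Thus $|u|\le K$ and
\begin{equation}\label{eq:u}
u(k)=\sum_{0\le s,t\le n_0}r_sr_t\,a(k-s+t),\qquad r_0=1.
\end{equation}
If $a(j)=\sum_\xi c_\xi e(\xi j)$ for $|j-k|\le n_0$, then
\begin{equation}\label{eq:mult}
u(k)=\sum_\xi c_\xi|R(\xi)|^2e(\xi k).
\end{equation}

\subsection{The Hankel matrices of $u$}

\begin{lemma}\label{lem:hankel}
If $r\ge n_1$ and $\det\Hk^k_r(a)\ne0$, then $\Hk^k_r(u)$ has at least $\beta r$ singular values that are $\ge1/4$.
\end{lemma}

\begin{proof}
Let $A$ be the lower triangular matrix $(r_{i-j})_{0\le i,j<r}$. It has determinant $1$ and norm at most $2$. Since $a$ is integer valued, the matrix $Y=A\,\Hk^k_r(a)A$ has $|\det Y|\ge1$. Also $\|Y\|\le4Hr$.

By \eqref{eq:u}, the $(i,j)$ entries of $Y$ and $\Hk^k_r(u)$ agree when $i\ge n_0$ and $j<r-n_0$. So their difference has rank at most $2n_0$. Writing $s_i=s_i(\Hk^k_r(u))$, we deduce from \eqref{eq:weyl} that
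\begin{equation}\label{eq:prod}
1\le(4Hr)^{2n_0}\prod_{i\le r-2n_0}s_i\le e^{r/10}\prod_{i\le r-2n_0}s_i .
\end{equation}
On the other hand, $\Hk^k_r(u)$ is the integral against $g(x)e(-kx)\,dx$ of the matrices $(e(-(i+j)x))_{i,j}$, each of trace norm $r$. Hence $\sum s_i\le Kr$.

Suppose that only $b<\beta r$ of the $s_i$ are $\ge1/4$. Their product is at most $(Kr/b)^b\le(K/\beta)^{\beta r}\le e^{r/10}$, since $K/\beta\le L$. At least $r/2$ factors remain in \eqref{eq:prod}, each less than $1/4$. Then $1\le e^{r/5}2^{-r}$, which is false.
\end{proof}

\section{Proof of Theorem \ref{thm:gen}}\label{sec:proof}

\subsection{Patterns and defects}

A {\em pattern} is a periodic sequence $W:\Z\to\{-H,\dots,H\}$ whose expansion
\[
W(k)=\sum_\xi c_\xi e(\xi k)
\]
has at most $n_1$ frequencies $\xi$ with $c_\xi\neq0$, all with denominator at most $L^{27}$. Its mean is $c_0$. Since $|c_\xi|\le H$, for every interval $I$ we have
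\begin{equation}\label{eq:partial}
\sum_{k\in I}\big(W(k)-c_0\big)\ll L^{53}.
\end{equation}

Write $\prod_{\xi\in\cF}(X-e(\xi))=\sum_j\Phi_jX^j$. We call $k\in\Z$ a {\em defect} if $\sum_j\Phi_j\,a(k+j)\ne0$. On an interval free of defects, $a$ is a linear combination of the sequences $e(\xi k)$ with $\xi\in\cF$. By Lemma \ref{lem:periodic}, this combination is a pattern if the interval contains at least $n_2$ integers, and it is nonnegative if $a$ is. Let $J$ be the number of defects. It is finite and positive.

\begin{proposition}\label{prop:defects}
We have $\log(3J)\ll\sqrt d\,\Lambda^4$.
\end{proposition}

\begin{proposition}\label{prop:scales}
Let $t$ be an integer with $2^t\ge n_2$. For all but $O(d\Lambda^4t+d\Lambda^6)$ integers $j\ge0$, the sequence $a$ agrees with a pattern on $[2^{j-t},2^{j+t}]$.
\end{proposition}

We assume these two propositions for the rest of this section.

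\subsection{Smooth scales}

Let $Q=\operatorname{lcm}(1,\dots,q)$, so that $\log Q\ll q$. According to which part of Theorem \ref{thm:gen} is being proved, put
\[
\begin{array}{llll}
\text{in case (1):}&\eta=1/(2q^2),&\ell_0=2n_2,&D=n_2;\\[2pt]
\text{in case (2):}&\eta=1/Q,&\ell_0=2n_2Q,&D=(n_2JQ)^3.
\end{array}
\]
A {\em scale} is a number $\ell=2^i\ell_0\le\sqrt N$ with $i\ge0$ an integer. For a real interval $I$, let $\langle a\rangle_I$ be the average of $y\mapsto a(\lfloor y\rfloor)$ over $I$. A scale $\ell$ is {\em smooth} if
\[
|\langle a\rangle_{I}-\langle a\rangle_{I+\ell}|\le\eta/2\qquad\text{for every real interval $I$ of length $\ell$.}
\]

\begin{lemma}\label{lem:few}
If $J$ and $\ell_0$ are at most $N^{1/4}$, then there are $O(\log(3J))$ smooth scales.
\end{lemma}

\begin{proof}
Let $I$ have length $\ell_0$, and suppose there is no defect within distance $1$ of it. Then $a$ agrees on $I$ with a pattern $W$ whose frequencies lie in $\cF$. We claim that
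\begin{equation}\label{eq:gap}
\langle a\rangle_I\ge\eta\ \text{ if }c_0>0,\qquad \langle a\rangle_I\le0\ \text{ otherwise.}
\end{equation}
In case (2), $W$ has period $Q$, so $\langle a\rangle_I=c_0\in Q^{-1}\Z$. In case (1), $W\ge0$ and so $|c_\xi|\le c_0$. Hence either $W=0$ or $1\le\max W\le q^2c_0$, and \eqref{eq:gap} follows from \eqref{eq:partial}.

Let $\omega(v)=\sin(\pi v/\eta)$ for $0\le v\le\eta$, and $\omega(v)=0$ otherwise. Define
\[
\Psi(\ell)=\sup_{\mathcal I}\sum_{I\in\mathcal I}\omega(\langle a\rangle_I),
\]
where $\mathcal I$ runs over finite families of non-overlapping intervals of length $\ell$. By \eqref{eq:gap}, $\Psi(\ell_0)\le3J$.

Let $\ell_1$ be the largest scale. Since $\sum_ka(k)=N$, the sum of $a$ over one of the at most $J+1$ maximal intervals free of defects is $\gg N^{3/4}$. That interval has length $\gg N^{3/4}$, and by \eqref{eq:partial} its pattern has positive mean. So by \eqref{eq:gap} some interval of length $\ell_1$ has average at least $\eta$. Sliding it towards infinity, we find one with average exactly $\eta/2$. Thus $\Psi(\ell_1)\ge1$.

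Every interval of length $2\ell$ contains an interval of length $\ell$ with the same average, again by continuity. Hence $\Psi(\ell)\ge\Psi(2\ell)$ for all $\ell$. Now let $\ell$ be smooth, and take an interval of length $2\ell$ with average $v\in(0,\eta)$. Its halves have averages $v\pm\mu$ with $|\mu|\le\eta/4$. As $\omega(y)\ge\sin(\pi y/\eta)$ on $[-\eta,2\eta]$,
\[
\omega(v+\mu)+\omega(v-\mu)\ge2\cos(\pi\mu/\eta)\,\omega(v)\ge\sqrt2\,\omega(v).
\]
So $\Psi(\ell)\ge\sqrt2\,\Psi(2\ell)$ for smooth $\ell$, and at most $2\log_2(3J)$ scales below $\ell_1$ are smooth.
\end{proof}

\begin{lemma}\label{lem:smooth}
Let $\ell\ge D^3$ be a scale. Suppose that $f$ has no sign change in $[1/(2D\ell),2D/\ell]$, and that $a$ agrees with a pattern $W$ on $[\ell/D^2,\ell D^2]$. Then $\ell$ is smooth.
\end{lemma}

\begin{proof}
The difference $\langle a\rangle_I-\langle a\rangle_{I+\ell}$ is linear in the position of $I$ between consecutive integers, so it suffices to consider $I$ with integer endpoints. It is then bounded in modulus by $\int_{-1/2}^{1/2}|f|m_\ell$, where
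\[
m_\ell(x)=\frac{|1-e(\ell x)|^2}{\ell\,|1-e(x)|}\ll\min\Big\{\ell|x|,\frac1{\ell|x|}\Big\}.
\]

We first treat the set $E=\{1/(D\ell)\le|x|\le D/\ell\}$. Fix a smooth even function $\chi$ on $\R$ that equals $1$ on $[-1,1]$, vanishes outside $[-2,2]$ and is non-increasing in $|x|$. For $y=\ell/D$ and for $y=2D\ell$,
\[
\int f(x)\chi(yx)\,dx=\frac1y\sum_ka(k)\hat\chi(k/y).
\]
Replacing $a(k)$ by $W(|k|)$ affects only the terms with $|k|<y/D$ or $|k|>yD/2$, and costs $O(1/D)$. Replacing $W$ by its mean $c_0$ then costs $O(L^{53}/y)=O(1/D)$, by \eqref{eq:partial} and partial summation. By Poisson summation, both integrals therefore equal $c_0+O(1/D)$.

The function $\chi(\ell x/D)-\chi(2D\ell x)$ is nonnegative and equals $1$ on $E$. Since $f$ is even, $f$ has constant sign on its support. Hence
\[
\int_E|f|m_\ell\ll\int_E|f|\ll1/D.
\]

Outside $E$ we have $m_\ell\ll1/D$. In case (1) this part of the integral is $\ll L^2/D$, by \eqref{eq:L1}.

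In case (2), $a(k+Q)=a(k)$ unless $[k,k+Q]$ contains a defect. Hence $|1-e(Qx)|\,|f(x)|\ll JQ$. For $|x|\le1/(2Q)$ this gives
\[
|f|m_\ell\ll J\min\{\ell,1/(\ell x^2)\},
\]
whose integral outside $E$ is $\ll J/D$. Since $Q$ divides $\ell$, the range $|x|>1/(2Q)$ contributes
\[
\ll\frac{JQ^2}{\ell}\int_\T\Big|\frac{1-e(\ell x)}{1-e(Qx)}\Big|dx\ll\frac{JQ^2L}{D^3}.
\]
In both cases the total is less than $\eta/2$.
\end{proof}

\subsection{Concluding the proof of Theorem \ref{thm:gen}}

We claim that
\begin{equation}\label{eq:final}
L\ll d\Lambda^4\log D+d\Lambda^6.
\end{equation}
If $J$ or $\ell_0$ exceeds $N^{1/4}$, this follows from Proposition \ref{prop:defects} and the inequality $\ell_0\le2D$. Otherwise there are $\gg L$ scales.

The hypotheses of Lemma \ref{lem:smooth} can fail in three ways. There are $O(\log D)$ scales below $D^3$. The sign changes exclude $O(d\log D)$ scales. By Proposition \ref{prop:scales} with $t=\lceil2\log_2D\rceil+1$, the last hypothesis excludes $O(d\Lambda^4\log D+d\Lambda^6)$ scales. All other scales are smooth, so there are $O(\sqrt d\,\Lambda^4)$ of them by Lemma \ref{lem:few} and Proposition \ref{prop:defects}. This proves \eqref{eq:final}.

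In case (1) we have $\log D\ll\Lambda$, so $L\ll d\Lambda^6$. In case (2) we have $\log D\ll d\Lambda^4$, so $L\ll d^2\Lambda^8$. \qed

\section{Proof of Proposition \ref{prop:defects}}\label{sec:defects}

\subsection{Detecting a defect}

We first show that every defect is visible in $g$ through a bounded test polynomial.

\begin{lemma}\label{lem:detect}
There is $\gamma\gg\Lambda^{-2}$ with the following property. For every defect $k$ there is a trigonometric polynomial $\tau$, with spectrum in $[k-2n_2,k+6n_2]$, such that
\[
\|\tau\|_\infty\le1\qquad\text{and}\qquad\int_\T g\bar\tau\ge\gamma .
\]
\end{lemma}

Lemma \ref{lem:hankel} will deal with defects near which $a$ has a large nonsingular Hankel matrix. The other defects need an arithmetic argument.

\begin{lemma}\label{lem:arith}
If a pattern $W=\sum c_\xi e(\xi k)$ has a frequency outside $\cF$, then
\[
\sum_\xi|c_\xi|\,|R(\xi)|^2\gg\Lambda^{-2}.
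\]
\end{lemma}

\begin{proof}
Let $m$ be the largest denominator of a frequency of $W$, so that $q<m\le L^{27}$. Let $\mathcal O$ be the set of the $\phi(m)$ fractions with denominator $m$. Fix a period of $W$. For each prime $p$ with $p^v\,\|\,m$, $v\ge1$, let $Q_p$ be obtained from this period by replacing its $p$-part with $p^{v-1}$.

Apply to $W$, for every $p\mid m$, the difference operator with step $Q_p$. This multiplies $c_\xi$ by $\prod_p(e(\xi Q_p)-1)$. The product vanishes unless the denominator of $\xi$ is a multiple of $m$, and hence equal to $m$. For $\xi\in\mathcal O$, the number $e(\xi Q_p)$ is a primitive $p$-th root of unity.

We obtain a nonzero integer sequence of period $m$. Its Fourier coefficients at $\mathcal O$, multiplied by $m$, are the Galois conjugates of a nonzero algebraic integer, so their product has modulus at least $1$. Also $\prod_{\xi\in\mathcal O}|e(\xi Q_p)-1|=p^{\phi(m)/(p-1)}$. By Mertens' theorem, $\prod_{p\mid m}p^{1/(p-1)}\ll\log m$. Therefore
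\begin{equation}\label{eq:gm}
\Big(\prod_{\xi\in\mathcal O}|c_\xi|\Big)^{1/\phi(m)}\gg\frac1{m\log m}.
\end{equation}

Next, at most $m/\Lambda^3$ points of $\mathcal O$ lie within $L^{-18}$ of $\Xi$. Indeed, if $m\le L^{10}$, then $\mathcal O$ is at distance at least $1/(mq)>L^{-18}$ from $\cF$, and each point of $\cZ$ is close to at most one point of $\mathcal O$. The count is then at most $d\le m/\Lambda^3$. If $m>L^{10}$, it is at most $L^3(1+2mL^{-18})\le m/\Lambda^3$.

Since $\phi(m)\gg m/\Lambda$, these points form a proportion $O(\Lambda^{-2})$ of $\mathcal O$. As $|c_\xi|\le H$ and $\log m\ll\Lambda$, the geometric mean of $|c_\xi|$ over the remaining points still satisfies \eqref{eq:gm}. At those points $|R|\ge1/2$. By the inequality of arithmetic and geometric means, the sum in the lemma is $\gg\phi(m)/(m\log m)\gg\Lambda^{-2}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:detect}]
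Put $k_0=k-2n_2$. Suppose first that $\det\Hk^{k_0}_r(a)\ne0$ for some $r\in[n_1,4n_2]$. By Lemma \ref{lem:hankel}, the trace norm of $\Hk^{k_0}_r(u)$ is at least $\beta r/4$. It equals $\sum_{i,j}\overline{U_{ij}}\,u(k_0+i+j)$ for some unitary matrix $U$. We may then take
\[
\tau(x)=\frac1r\sum_{0\le i,j<r}U_{ij}\,e\big((k_0+i+j)x\big),
\]
which is bounded by $1$ because $\|U\|=1$.

Suppose now that there is no such $r$. By Lemmas \ref{lem:kronecker} and \ref{lem:periodic}, $a$ agrees with a pattern $W=\sum c_\xi e(\xi j)$ on $[k_0+n_1,k+2n_2-1]$. Since $k$ is a defect, $W$ has a frequency outside $\cF$. By \eqref{eq:mult},
\[
u(k+j)=\sum_\xi b_\xi e(\xi j)\quad(|j|\le n_2),\qquad b_\xi=c_\xi|R(\xi)|^2e(\xi k).
\]
Let $F(x)=\big(\sin(\pi n_2x)/(n_2\sin\pi x)\big)^2$. Choose $\omega_\xi$ of modulus one with $\bar\omega_\xi b_\xi=|b_\xi|$, and put
\[
\tau_0(x)=e(kx)\sum_\xi\omega_\xi F(x+\xi),
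\]
the sum being over the frequencies of $W$. These number at most $n_1$ and are $L^{-54}$-separated. Also $F\le L^{-48}$ at distance at least $L^{-54}/2$ from $0$. Hence $|\tau_0|\le2$, and
\[
\Big|\int_\T g\bar\tau_0\Big|=\Big|\sum_{\xi,\xi'}\bar\omega_\xi b_{\xi'}F(\xi'-\xi)\Big|\ge\frac12\sum_\xi|b_\xi|\gg\Lambda^{-2}
\]
by Lemma \ref{lem:arith}. We take for $\tau$ a suitable unimodular multiple of $\tau_0/2$.
\end{proof}

\subsection{Concluding the proof of Proposition \ref{prop:defects}}

We follow the construction of \cite{MPS}, with the polynomials of Lemma \ref{lem:detect} in place of characters. Let $k_1$ be the largest defect, and let $k_{i+1}$ be the largest defect not exceeding $k_i-20n_2$. This selects $J'\ge J/(20n_2)$ defects. Their test polynomials $\tau_i$ have disjoint spectra.

By \eqref{eq:mult}, $u(k)=0$ unless there is a defect within $n_0$ of $k$. Therefore
\begin{equation}\label{eq:tail}
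\sum_{k\ge k_i-2n_2}|u(k)|^2\ll K^2n_2\,i\qquad(1\le i\le J').
\end{equation}
Let $B\ge4$ be an integer, and let $s$ be the largest integer with $B^s\le J'$. For $1\le j\le s$ put
\[
\theta_j=B^{-j}\sum_{i\le B^j}\tau_i .
\]
Then $\|\theta_j\|_\infty\le1$, $\|\theta_j\|_2\le B^{-j/2}$ and $\int g\bar\theta_j\ge\gamma$. Let $h_j$ be the function with spectrum in $[0,\infty)$, real mean, and real part $|\theta_j|$. Then $\|h_j\|_2\le\sqrt2\,B^{-j/2}$.

Define $\Theta_0=0$ and $\Theta_j=\Theta_{j-1}e^{-h_j}+\theta_j/2$. Since $e^{-y}+y/2\le1$ on $[0,1]$, induction gives $|\Theta_j|\le1$. Moreover
\[
2\Theta_s=\sum_{j=1}^s(\theta_j+\varepsilon_j),\qquad \varepsilon_j=\theta_j\big(e^{-(h_{j+1}+\dots+h_s)}-1\big).
\]
The spectrum of $\varepsilon_j$ lies in $[k_{B^j}-2n_2,\infty)$. As $|e^{-z}-1|\le|z|$ for $\operatorname{Re}z\ge0$, we have $\|\varepsilon_j\|_2\ll B^{-(j+1)/2}$. By \eqref{eq:tail},
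\[
\Big|\int_\T g\bar\varepsilon_j\Big|\ll K\sqrt{n_2/B}.
\]
This is at most $\gamma/2$ for a suitable $B\ll K^2n_2/\gamma^2$, and then $\log B\ll\Lambda$. Hence
\[
K\ge\operatorname{Re}\int_\T g\bar\Theta_s\ge s\gamma/4 .
\]
We conclude that $\log(3J)\ll(s+1)\Lambda\ll K\Lambda/\gamma\ll\sqrt d\,\Lambda^4$. \qed

\section{Proof of Proposition \ref{prop:scales}}\label{sec:scales}

\subsection{The basic setting}

Call an integer $r\ge0$ {\em normal} if $r=0$ or $\det\Hk^1_r(a)\ne0$. Let $r<r'$ be consecutive normal indices, where $r'=\infty$ if $r$ is the last one. We call $(r,r')$ a {\em gap}. By Lemma \ref{lem:kronecker}, $a$ satisfies on the gap a linear recurrence of some order $\rho\le r$, with nonzero constant term. All $\rho\times\rho$ Hankel matrices of $a$ with entries taken from the gap are nonsingular.

We shall show that the normal indices occupy few dyadic ranges, and that the long gaps with large $\rho$ also occupy few.

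\subsection{Toeplitz determinants}

Put $\lambda=8K/\beta$. Let $G\ge0$ be a function on $\T$ with $\|G\|_1\le K$. Define
\[
T_m=\big(\hat G(i-j)\big)_{0\le i,j<m},\qquad X_m=\lambda I+T_m,\qquad \varphi_G(m)=\frac1m\log\det(X_m/\lambda).
\]
The ratio $\det X_{m+1}/\det X_m$ is the minimum of $\int|P(e(x))|^2(\lambda+G(x))\,dx$ over monic $P$ of degree $m$, so it does not increase with $m$. Hence
\begin{equation}\label{eq:budget}
K/\lambda\ge\varphi_G(1)\ge\varphi_G(2)\ge\dots\ge0.
\end{equation}

Let $M$ be a multiple of $m$, and let $X$ be the block diagonal matrix formed by $M/m$ copies of $X_m$. Let $\nu_1\ge\dots\ge\nu_M>0$ be the eigenvalues of $X^{-1/2}X_MX^{-1/2}$. This matrix has identity blocks on its diagonal, so $\sum\nu_i=M$. Therefore
\begin{equation}\label{eq:gain}
M\big(\varphi_G(m)-\varphi_G(M)\big)=-\sum_i\log\nu_i=\sum_i(\nu_i-1-\log\nu_i),
\end{equation}
and every term of the last sum is nonnegative.

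\begin{lemma}\label{lem:normalize}
Suppose that an $m\times m$ matrix $A$ has at least $\beta m/2$ singular values $\ge1/8$. Then $X_m^{-1/2}AX_m^{-1/2}$ has at least $\beta m/4$ singular values $\ge1/(16\lambda)$.
\end{lemma}

\begin{proof}
Since $T_m$ has trace at most $Km$, the number $b$ of eigenvalues of $X_m$ exceeding $2\lambda$ is at most $\beta m/8$. By \eqref{eq:weyl}, $s_{i+2b}(A)\le2\lambda\,s_i(X_m^{-1/2}AX_m^{-1/2})$.
\end{proof}

\subsection{Counting the normal indices}

\begin{lemma}\label{lem:normal}
Only $O(d\Lambda^4)$ of the ranges $[2^i,2^{i+1})$ contain a normal index.
\end{lemma}

\begin{proof}
The indices below $n_1$ occupy $O(\Lambda)$ ranges. Let $r\ge n_1$ be normal. Write $g=g_+-g_-$, where $g_\pm$ are the positive and negative parts of $g$. By Lemma \ref{lem:hankel} and \eqref{eq:weyl}, for one of the choices $G=g_\pm$ the matrix $\Hk^1_r(\hat G)$ has at least $\beta r/2$ singular values $\ge1/8$.

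Reversing the order of its columns turns this matrix into the lower left $r\times r$ block $A$ of $T_{2r}$. In \eqref{eq:gain} with $m=r$ and $M=2r$, the $\nu_i$ are the numbers $1\pm s_i$, where $s_i=s_i(X_r^{-1/2}AX_r^{-1/2})$. By Lemma \ref{lem:normalize},
\[
\varphi_G(r)-\varphi_G(2r)=-\frac1{2r}\sum_i\log(1-s_i^2)\gg\frac{\beta}{\lambda^2}.
\]
Choose one normal $r\ge n_1$ from each range $[2^i,2^{i+1})$ that contains one. For $i$ of a given parity, the intervals $[r,2r]$ are disjoint. Applying \eqref{eq:budget} to $g_+$ and $g_-$, we find that the number of such ranges is $\ll K\lambda/\beta\ll d\Lambda^4$.
\end{proof}

\subsection{Gaps of large order}

Call a gap $(r,r')$ {\em wide} if $\rho>n_1$ and $r'\ge n_2r$.

\begin{lemma}\label{lem:wide}
Only $O(d\Lambda^6)$ powers of $2$ lie in wide gaps.
\end{lemma}

\begin{proof}
Let $(r,r')$ be wide. Any $2\rho-1$ consecutive integers in it include a defect. Otherwise $a$ would be a combination of at most $q^2<\rho$ exponentials there, and a $\rho\times\rho$ Hankel matrix would be singular. Thus
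\begin{equation}\label{eq:ratio}
r'\ll J\rho .
\end{equation}

Let $M$ be the largest multiple of $\rho$ not exceeding $r'/8$, and put
\[
A=\big(u(2M+i-j)\big)_{0\le i,j<M}.
\]
The interval $[M-n_0,3M+n_0]$ lies in the gap. So by \eqref{eq:u} the sequence $u$ satisfies the recurrence of order $\rho$ on $[M,3M]$, and $A$ has rank at most $\rho$. Each diagonal $\rho\times\rho$ block of $A$ is $\Hk^{2M-\rho+1}_\rho(u)$ with its columns reversed, and Lemma \ref{lem:hankel} applies to it.

Take $G=|g|$ and $m=\rho$ in \eqref{eq:gain}, and put $\tilde A=X^{-1/2}AX^{-1/2}$. Applying Lemma \ref{lem:normalize} to the $M/\rho$ diagonal blocks, we see that the trace norm of $\tilde A$ is at least $\beta M/(64\lambda)$.

On the other hand, $A$ is the Toeplitz matrix of $e(-2Mx)g(x)$, a function of modulus $G$. So for all vectors $v,v'$,
\[
|\langle Av,v'\rangle|\le\tfrac12\langle X_Mv,v\rangle+\tfrac12\langle X_Mv',v'\rangle .
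\]
Apply this to the images under $X^{-1/2}$ of the at most $\rho$ pairs of singular vectors of $\tilde A$ with nonzero singular value, and sum. We obtain
\[
\nu_1+\dots+\nu_\rho\ge\frac{\beta M}{64\lambda}\ge4\rho,
\]
where the last inequality holds because $M/\rho\ge n_2/16$. The function $\nu-1-\log\nu$ is convex, and it is at least $\nu/4$ for $\nu\ge4$. Hence \eqref{eq:gain} and \eqref{eq:budget} give
\[
\varphi_G(\rho)-\varphi_G(r')\ge\varphi_G(\rho)-\varphi_G(M)\ge\frac{\beta}{256\lambda}.
\]

Associate to each wide gap the interval $[\rho,r']$, which contains it. By \eqref{eq:budget}, a maximal family of pairwise disjoint such intervals has at most $256K/\beta$ members. Every other such interval meets one of them. On a logarithmic scale all these intervals have length $O(\log(3J))$, by \eqref{eq:ratio}. So the number of powers of $2$ in their union is
\[
\ll\frac K\beta\log(3J)\ll d\Lambda^6,
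\]
by Proposition \ref{prop:defects}.
\end{proof}

\subsection{Concluding the proof of Proposition \ref{prop:scales}}

Discard the integers $j\le t$, and those $j$ for which $[2^{j-t},2^{j+t}]$ contains a normal index. By Lemma \ref{lem:normal} this removes $O(d\Lambda^4t)$ values. For every other $j$, the interval lies in a gap with $r'\ge4^tr\ge n_2r$, and it contains at least $n_2$ integers. If $\rho\le n_1$, then $a$ agrees with a pattern on the interval, by Lemma \ref{lem:periodic}. If $\rho>n_1$, the gap is wide, and by Lemma \ref{lem:wide} this happens for $O(d\Lambda^6)$ values of $j$. \qed

\appendix

\section{Linear recurrences}

A sequence $W$ {\em satisfies} the polynomial $P=\sum_jP_jX^j$ if $\sum_jP_jW(k+j)=0$ for all $k$ in its domain. If $P(0)\neq0$, a solution is determined on all of $\Z$ by any $\deg P$ consecutive values. The first lemma is a finite form of Kronecker's rationality criterion.

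\begin{lemma}\label{lem:kronecker}
Let $b$ be a sequence, let $k_0\in\Z$, and let $0\le r<r'\le\infty$. Suppose that $r=0$ or $\det\Hk^{k_0}_r(b)\ne0$, and that $\det\Hk^{k_0}_m(b)=0$ for $r<m<r'$. Then there are a polynomial $P$ of degree $\rho\le r$ with $P(0)\ne0$, and a sequence $W$ on $\Z$ satisfying $P$, such that
\[
b(k)=W(k)\qquad\text{for }k_0+r\le k\le k_0+r'-2 .
\]
Moreover, $\Hk^k_\rho(W)$ is nonsingular for every $k$.
\end{lemma}

\begin{proof}
We may take $k_0=0$. There is a monic polynomial $P^*$ of degree $r$ such that the numbers $\epsilon_s=\sum_jP^*_j\,b(s+j)$ vanish for $0\le s<r$. Suppose that $\epsilon_s$ is the first of them that does not vanish.

By column operations on $\Hk^0_{s+1}(b)$, we can replace the entries in the columns $j\ge r$ by $\epsilon_{i+j-r}$. The result is block triangular, and its determinant is $\pm\epsilon_s^{\,s+1-r}\det\Hk^0_r(b)\ne0$. So $s+1\ge r'$.

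Hence $b$ agrees for $0\le k\le r+r'-2$ with a sequence $b^*$ on $k\ge0$ that satisfies $P^*$. Write $P^*=X^{r-\rho}P$ with $P(0)\ne0$. Let $W$ be the solution of $P$ that agrees with $b^*$ for $k\ge r-\rho$.

If some $\Hk^k_\rho(W)$ were singular, a null vector would give a nonzero polynomial $P'$ of degree less than $\rho$ such that $\sum_jP'_jW(\cdot+j)$ vanishes at $\rho$ consecutive integers, and so identically. Then $b^*$ would satisfy $X^{r-\rho}P'$, which has degree less than $r$. This would make $\Hk^0_r(b^*)=\Hk^0_r(b)$ singular.
\end{proof}

\begin{lemma}\label{lem:periodic}
Let $W$ be a sequence on $\Z$ that satisfies a polynomial $P$ of degree at most $n_1$ with $P(0)\ne0$. Suppose that at $n_2$ consecutive integers $W$ takes values in a set $S\subseteq\{-H,\dots,H\}$. Then all values of $W$ lie in $S$, and $W$ is a pattern.
\end{lemma}

\begin{proof}
The pointwise products of at most $2H+1$ solutions of $P$ span a space of dimension at most $(n_1+1)^{2H+1}=n_2$, on which the shift acts invertibly. By the Cayley--Hamilton theorem, an element of this space that vanishes at $n_2$ consecutive integers vanishes identically. This applies to $\prod_{v\in S}(W-v)$, so $W$ takes values in $S$.

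A solution of $P$ with finitely many values is periodic. For each of its frequencies $\xi$, the number $e(\xi)$ is a root of $P$, so there are at most $n_1$ frequencies. Since $W$ is integer valued, if one fraction with denominator $m$ is a frequency then all of them are. Thus $\phi(m)\le n_1$, which forces $m\le L^{27}$.
\end{proof}

\end{document}
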